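\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\defstyle}[1]{\textbf{#1}}
\newcommand{\myprob}[1]{\mathbb P\left[#1\right]}
\newcommand{\expect}[1]{\mathbb E\left[#1\right]}
\newcommand{\bs}[1]{\boldsymbol{#1}}
\newcommand{\XX}{\mathbb X}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\hexp}{\delta_*}
\newcommand{\energy}{\mathcal E}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
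\numberwithin{equation}{section}

\begin{document}

\title{Unimodular Random Metrics and Measure Equivalence of Hyperbolic Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this work, we prove that lattices in $\SO(n,1)$ and $\SO(m,1)$ are measure equivalent only if $n=m$. The new case is that of odd dimensions, in which all $L^2$-Betti numbers vanish. We also prove that for $n\geq 3$, lattices in $\SU(n,1)$ are not measure equivalent to real hyperbolic lattices. No integrability of the coupling is assumed. Together with known results, this classifies the lattices of simple Lie groups up to measure equivalence, except for the single pair $\SO(4,1)$, $\SU(2,1)$. The proof introduces an invariant, the least critical exponent of an invariant random strongly hyperbolic metric on a group, and shows that it equals the volume entropy for these lattices. It is computed by extending the metric to the continuum, restricting it to a random three-dimensional plane, and applying the mass transport principle.
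\end{abstract}

\section{Introduction}

\textit{Measure equivalence (ME)}, introduced by Gromov~\cite{Gr93}, is a relation between countable groups that is modeled on the relation between two lattices of one locally compact group. It appears in ergodic theory as stable orbit equivalence of free measure preserving actions. One of the first questions in the subject is whether the ME class of a lattice in a simple Lie group determines the ambient group. We answer this question for the isometry groups of real hyperbolic spaces.

Subsection~\ref{intro:literature} reviews what is known about the question. The new results and the method are described in the two subsections after it.

\subsection{Measure Equivalence of Lattices in the Literature}
\label{intro:literature}

In higher rank, the ambient group is determined by the work of Zimmer~\cite{Zi80}, and Furman~\cite{Fu99} described the whole ME class. In rank one, the known results come from numerical invariants; see the survey~\cite{Fu11}. The \textit{Cowling--Haagerup constant}~\cite{CoHa89} was used in~\cite{CoZi89} to distinguish the groups $\Sp(n,1)$. However, it is equal to $1$ for all of the groups $\SO(n,1)$ and $\SU(n,1)$.

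Gaboriau~\cite{Ga02} proved that ME groups have proportional \textit{$L^2$-Betti numbers}. For a lattice of a rank one symmetric space of real dimension $N$, the $j$-th $L^2$-Betti number is nonzero exactly when $2j=N$~\cite{Do79,Bo85}. This distinguishes the groups $\SO(2n,1)$ from each other, and also the groups $\SU(n,1)$ from each other. Two cases are left out:
\begin{enumerate}[(i)]
	\item $\SO(n,1)$ against $\SO(m,1)$ for odd $n$ and $m$, where all of the numbers vanish;
	\item $\SO(2n,1)$ against $\SU(n,1)$ for $n\geq 2$, where the numbers are proportional.
\end{enumerate}
In the first case, the \textit{ergodic dimension} of~\cite{Ga02} shows that $n$ and $m$ cannot differ by more than a factor of about two. The upper bound on the ergodic dimension was improved by one in~\cite{CGMT} (see also~\cite{GaNo21}), which does not change this factor.

Much more is known if the coupling is assumed to be \textit{integrable}. Bader, Furman and Sauer~\cite{BFS13} proved that for $n\geq3$, a finitely generated group that is $L^1$-ME to a lattice of $\mathbb H^n_{\mathbb R}$ is itself such a lattice, up to a finite kernel. Dropping this assumption changes the problem substantially; e.g., closed surface groups are ME to free groups, and hence, the dimension of the boundary is not an ME invariant. To the best of our knowledge, both~(i) and~(ii) have remained open for general couplings.

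\subsection{Classification by the Hyperbolic Exponent}

The main task of this work is to define and compute a new invariant. For a countable group $\Gamma$, we consider random pseudo-metrics on $\Gamma$ that are invariant in law and satisfy a four-point inequality valid in all CAT($-1$) spaces. The \textit{hyperbolic exponent} $\hexp(\Gamma)$ is the infimum of their critical exponents (Section~\ref{sec:exponent}). It is easy to see that $\hexp$ is an ME invariant, and that it is even monotone under \textit{measure embeddings} (Section~\ref{sec:basic}). Our main result, Theorem~\ref{thm:main}, states that for $n\geq 3$,
\[
	\hexp(\Gamma)=
	\begin{cases}
		n-1 & \text{if $\Gamma$ is a lattice in } \SO(n,1),\\
		2n & \text{if $\Gamma$ is a lattice in } \SU(n,1),\\
		4n+2 & \text{if $\Gamma$ is a lattice in } \Sp(n,1).
	\end{cases}
\]
In words, no random hyperbolic metric grows more slowly than the symmetric one. This is false for $\SO(2,1)$, whose lattices have exponent zero.

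The consequences are given in Section~\ref{sec:applications}. Case~(i) is settled completely, in a stronger form: A lattice in $\SO(n,1)$ measure embeds in a lattice in $\SO(m,1)$ if and only if $n\leq m$. Case~(ii) is settled for all $n\geq 3$. We are not able to decide case~(ii) for $n=2$, which is now the only undecided pair of simple Lie groups (Problem~\ref{prob:SU21}).

\subsection{Relation to Unimodularity and Palm Theory}

The strategy has a parallel in Khezeli's theory of \textit{unimodular random measured metric spaces}~\cite{Kh23}, which extends the \textit{mass transport principle (MTP)} of~\cite{Ha97,AlLy07} from graphs to continuum spaces with additional random structures. In that theory, one may move the root to a typical point of a second measure, possibly a singular one, without losing unimodularity. One may also pass to a discrete subset, where the tools for countable equivalence relations become available.

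Our proof has analogues of both operations. A coupling is first turned into an additional random metric on the symmetric space. The benefit of the continuum is that it has a totally geodesic copy of $\mathbb H^3_{\mathbb R}$ through every point in every direction, whatever the subgroups of the lattice are. In Section~\ref{sec:plane}, we show that such a plane is thin when it is seen from a typical point of it: If the random metric grows more slowly than the volume of the whole space, then its exponent on the plane is below $2$. We then pass to a lattice in the plane. In Section~\ref{sec:betti}, the MTP shows that an exponent below $2$ is incompatible with the vanishing of the first $L^2$-Betti number. Since our base spaces are homogeneous, the formulas that we need are elementary, and we prove them directly.

Some ingredients should be credited. For actions of lattices, as opposed to couplings, lower bounds on the critical exponent are due to Bourdon~\cite{Bo96} and Shalom~\cite{Sh00}. The latter compares the critical exponent with the integrability of representations that have nonzero first cohomology, and this idea is present here as well. The $\ell^p$-cocycle of a hyperbolic metric that we use is a random version of the one in~\cite{Ni19}; see also~\cite{BoPa03}. The three lemmas of Section~\ref{sec:betti} are variants of known facts, and references are given there.

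\section{The Hyperbolic Exponent}
\label{sec:exponent}

In this section, we define the invariant, give two examples and state the main theorem.

\subsection{Notation}
\label{subsec:notation}

Let $n\geq 2$ and let $\XX$ be the $n$-dimensional hyperbolic space over the reals, the complex numbers or the quaternions. Let $q\in\{1,2,4\}$ be the real dimension of the field. The metric $d$ of $\XX$ is normalized such that the maximum of the sectional curvature is $-1$. So, $\XX$ is a CAT($-1$) space. A \defstyle{lattice of $\XX$} means a lattice in $\SO(n,1)$, $\SU(n,1)$ or $\Sp(n,1)$ respectively, and $G$ denotes the identity component of this group. Fix a root $o\in\XX$. Its stabilizer in $G$ is compact and acts transitively on every sphere centered at $o$. The sphere of radius $r$ has area
\[
	A(r)=c\,(\sinh r)^{qn-1}(\cosh r)^{q-1},
\]
where $c>0$ is a constant. For $r\geq 1$, this is comparable to $e^{hr}$, where
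\[
	h=h(\XX):=qn+q-2
\]
is the \defstyle{volume entropy}. If $n\geq 3$, then $G$ contains the identity component $H$ of $\SO(3,1)$ as a block of real matrices. We choose $o$ such that the orbit $P:=Ho$ is a totally geodesic subspace isometric to $\mathbb H^3_{\mathbb R}$. The volume measures of $\XX$ and $P$ are denoted by $\vol$ and $\vol_P$.

The identity element of a group is denoted by $1$, and $\beta_j^{(2)}$ denotes the $j$-th $L^2$-Betti number.

\begin{convention}
	Random objects are written in bold. They are defined on a standard probability space $\Omega$ on which the group under consideration acts measurably and preserves the measure. A random function $\bs g_\omega(x,y,\ldots)$ is called \defstyle{equivariant} if it is jointly measurable and $\bs g_{\gamma\omega}(\gamma x,\gamma y,\ldots)=\bs g_\omega(x,y,\ldots)$ for all $\gamma$ in the group. A countable group acts on itself by left multiplication, and in this case, invariant null sets of $\Omega$ are discarded without mention. The argument $\omega$ is usually omitted.
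\end{convention}

Let $\Lambda$ be a countable group and let $B$ and $B'$ be finite sets on which $\Lambda$ acts trivially. For every equivariant function $\bs g\geq 0$ on $(\Lambda\times B)\times(\Lambda\times B')$, one has the MTP
\begin{equation}
	\label{eq:MTP}
	\sum_{b\in B}\expect{\sum_{j\in\Lambda\times B'}\bs g((1,b),j)}
	=\sum_{b'\in B'}\expect{\sum_{i\in\Lambda\times B}\bs g(i,(1,b'))}.
\end{equation}
Indeed, $\bs g((1,b),(x,b'))$ and $\bs g((x^{-1},b),(1,b'))$ have the same expectation.

\subsection{Strongly Hyperbolic Pseudo-Metrics}

All pseudo-metrics in this work take finite values.

\begin{definition}
	A pseudo-metric $\rho$ is \defstyle{strongly hyperbolic} if for all points $x,y,z,w$,
	\begin{equation}
		\label{eq:SH}
		e^{(\rho(x,z)+\rho(y,w))/2}\leq e^{(\rho(x,w)+\rho(y,z))/2}+e^{(\rho(x,y)+\rho(z,w))/2}.
	\end{equation}
\end{definition}

This notion is due to Nica and \v{S}pakula~\cite{NiSp16}, who proved that the metric of every CAT($-1$) space satisfies~\eqref{eq:SH}. It is clear that the pull-back of a strongly hyperbolic pseudo-metric under an arbitrary map is strongly hyperbolic. We will use~\eqref{eq:SH} only through the following estimate.

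\begin{lemma}
	\label{lem:fourpoint}
	If $\rho$ is strongly hyperbolic, then for all $x,y,z,w$,
	\[
		\left|\rho(x,z)-\rho(x,w)-\rho(y,z)+\rho(y,w)\right|\leq 2e^{\rho(x,y)+\rho(z,w)}e^{-\rho(x,z)}.
	\]
\end{lemma}

\begin{proof}
	Let $a:=\rho(x,z)+\rho(y,w)$, $b:=\rho(x,w)+\rho(y,z)$ and $c:=\rho(x,y)+\rho(z,w)$. By~\eqref{eq:SH} and the same inequality with $z$ and $w$ swapped, $|e^{a/2}-e^{b/2}|\leq e^{c/2}$. By the triangle inequality, both $a$ and $b$ are at least $2\rho(x,z)-c$. So, the mean value theorem gives $\frac12|a-b|e^{\rho(x,z)-c/2}\leq e^{c/2}$, which is the claim.
\end{proof}

\subsection{Equivariant Random Pseudo-Metrics}

\begin{definition}[Hyperbolic Exponent]
	\label{def:exponent}
	The \defstyle{hyperbolic exponent} $\hexp(\Gamma)$ of a countable group $\Gamma$ is the infimum of those $s>0$ for which there exists an equivariant random strongly hyperbolic pseudo-metric $\bs\rho$ on $\Gamma$ (on some probability space) such that
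	\begin{equation}
		\label{eq:poincare}
		\sum_{\gamma\in\Gamma}e^{-s\bs\rho(1,\gamma)}<\infty\quad\text{a.s.}
	\end{equation}
	If there is no such $s$, let $\hexp(\Gamma):=\infty$.
\end{definition}

Note that no moment condition is imposed on $\bs\rho$. Also, by the triangle inequality, the convergence in~\eqref{eq:poincare} does not change if $1$ is replaced by any other point. Hence, it is an invariant event.

\begin{example}[Isometric Actions]
	\label{ex:action}
	Assume $\Gamma$ acts by isometries on a CAT($-1$) space $Z$ and let $z\in Z$. The \defstyle{critical exponent} $\delta(\Gamma,Z)$ is the infimum of those $s$ for which $\sum_\gamma e^{-sd(z,\gamma z)}<\infty$. The deterministic pseudo-metric $d(\gamma z,\gamma'z)$ shows that $\hexp(\Gamma)\leq\delta(\Gamma,Z)$. In particular, a volume comparison gives $\hexp(\Gamma)\leq h(\XX)$ for every lattice $\Gamma$ of $\XX$.
\end{example}

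\begin{example}[Free Groups]
	\label{ex:free}
	The Cayley tree of a finitely generated free group is CAT($-1$) for any choice of the edge length. By letting the length tend to infinity, one finds that the hyperbolic exponent is zero. By Lemma~\ref{lem:monotone} below, the same holds for all lattices of $\mathbb H^2_{\mathbb R}$, since they are ME to free groups.
\end{example}

We can now state the main theorem. Its proof is completed in Subsection~\ref{subsec:proof}.

\begin{theorem}[Exponent of Lattices]
	\label{thm:main}
	Let $\XX$ be the real, complex or quaternionic hyperbolic space of dimension $n\geq 3$ over its field. Then, $\hexp(\Gamma)=h(\XX)$ for every lattice $\Gamma$ of $\XX$.
\end{theorem}

\section{Basic Properties of the Exponent}
\label{sec:basic}

In this section, we transfer random pseudo-metrics along a coupling, and then from a lattice to the continuum.

\subsection{Measure Embeddings}

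\begin{definition}
	Let $\Gamma$ and $\Gamma'$ be countable groups. A \defstyle{coupling} is a nonzero $\sigma$-finite standard measure space $(\Sigma,\nu)$ with commuting measure preserving actions of $\Gamma$ and $\Gamma'$, together with measurable sets $Y$ and $Y'$ such that both $(\gamma Y)_{\gamma\in\Gamma}$ and $(\gamma'Y')_{\gamma'\in\Gamma'}$ are partitions of $\Sigma$. We say that $\Gamma$ \defstyle{measure embeds} in $\Gamma'$ if there is a coupling with $\nu(Y')<\infty$. The groups are \defstyle{measure equivalent} if there is a coupling in which both $\nu(Y)$ and $\nu(Y')$ are finite.
\end{definition}

Measure embeddings are called \textit{measure subgroup couplings} in~\cite{DKLT22}. A discrete subgroup of a Lie group measure embeds in every lattice of that group: Let $\Sigma$ be the Lie group with its Haar measure, and let the two subgroups act from the left and from the right. Similarly, every subgroup of a countable group $\Gamma'$ measure embeds in $\Gamma'$.

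\begin{lemma}[Monotonicity]
	\label{lem:monotone}
	If $\Gamma$ measure embeds in $\Gamma'$, then $\hexp(\Gamma)\leq\hexp(\Gamma')$. In particular, $\hexp$ is an ME invariant.
\end{lemma}

\begin{proof}
	Let $\bs\rho'$ be a pseudo-metric on $\Gamma'$ as in Definition~\ref{def:exponent} for the parameter $s$, defined on $\Omega'$. For $\sigma\in\Sigma$, define $\pi(\sigma)\in\Gamma'$ by $\sigma\in\pi(\sigma)Y'$. Then, $\pi(\gamma'\sigma)=\gamma'\pi(\sigma)$. Let $\Omega$ be the quotient of $\Sigma\times\Omega'$ by the diagonal action of $\Gamma'$. It is identified with $Y'\times\Omega'$, which has finite measure, and the action of $\Gamma$ on the first coordinate induces a measure preserving action on $\Omega$. Normalize the measure and let
	\[
		\bs\rho_{(\sigma,\omega)}(\gamma_1,\gamma_2):=\bs\rho'_{\omega}\left(\pi(\gamma_1^{-1}\sigma),\pi(\gamma_2^{-1}\sigma)\right).
	\]
	The right hand side is not changed by the diagonal action of $\Gamma'$. So, this defines an equivariant random strongly hyperbolic pseudo-metric on $\Gamma$.

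	To prove~\eqref{eq:poincare}, fix $\gamma_0\in\Gamma$ and let $Y_0:=Y'\cap\gamma_0Y$. One has $\pi=1$ on $Y_0$, and the sets $\gamma^{-1}Y_0$, for $\gamma\in\Gamma$, are pairwise disjoint. Therefore, for almost every $\omega$,
	\[
		\int_{Y_0}\sum_{\gamma\in\Gamma}e^{-s\bs\rho_{(\sigma,\omega)}(1,\gamma)}d\nu(\sigma)
		\leq\int_\Sigma e^{-s\bs\rho'_\omega(1,\pi(\sigma))}d\nu(\sigma)
		=\nu(Y')\sum_{\gamma'\in\Gamma'}e^{-s\bs\rho'_\omega(1,\gamma')}<\infty.
	\]
	Since countably many such sets $Y_0$ cover $Y'$, the claim follows.
\end{proof}

\subsection{Extension to the Continuum}

An equivariant random pseudo-metric on $\XX$ always refers to the action of the whole group $G$. In the language of~\cite{Kh23}, it plays the role of an additional random structure on the unimodular space $[\XX,o,\vol]$.

\begin{lemma}[Extension]
	\label{lem:extension}
	Let $\Gamma\subseteq G$ be a torsion-free lattice and $s>\hexp(\Gamma)$. Then, there exists an equivariant random strongly hyperbolic pseudo-metric $\bs\rho$ on $\XX$ such that
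	\begin{equation}
		\label{eq:integral}
		\int_{\XX}e^{-s\bs\rho(o,y)}d\vol(y)<\infty\quad\text{a.s.}
	\end{equation}
\end{lemma}

\begin{proof}
	Let $\bs\rho'$ be a pseudo-metric on $\Gamma$ as in Definition~\ref{def:exponent} for the parameter $s$, defined on $\Omega'$. Since $\Gamma$ acts freely and properly on $\XX$, there is a Borel set $D$ such that $(\gamma D)_\gamma$ is a partition of $\XX$, and $\vol(D)<\infty$. Define $\tau:\XX\to\Gamma$ by $y\in\tau(y)D$. Then, $\tau(\gamma y)=\gamma\tau(y)$.

	Let $\Omega$ be the quotient of $G\times\Omega'$ by the action $\gamma(g,\omega):=(g\gamma^{-1},\gamma\omega)$. The group $G$ acts on $\Omega$ by left multiplication in the first coordinate. Since $\Gamma$ is a lattice, the product of the Haar measure with the measure of $\Omega'$ induces a $G$-invariant probability measure on $\Omega$ after normalization. Let
	\[
		\bs\rho_{(g,\omega)}(x,y):=\bs\rho'_\omega\left(\tau(g^{-1}x),\tau(g^{-1}y)\right).
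	\]
	This is well defined on $\Omega$, is $G$-equivariant and is strongly hyperbolic. The integral in~\eqref{eq:integral} is equal to $\vol(D)\sum_\gamma\exp\left(-s\bs\rho'_\omega(\tau(g^{-1}o),\gamma)\right)$, which is finite a.s.
\end{proof}

\section{Groups with Vanishing First $L^2$-Betti Number}
\label{sec:betti}

This section is devoted to the following lower bound. It will be applied to the fundamental group of a closed hyperbolic $3$-manifold, for which it is sharp.

\begin{theorem}
	\label{thm:two}
	Let $\Lambda$ be a finitely generated group that contains a non-abelian free subgroup and satisfies $\beta_1^{(2)}(\Lambda)=0$. Then, every equivariant random strongly hyperbolic pseudo-metric $\bs\rho$ on $\Lambda$ satisfies
	\[
		\sum_{z\in\Lambda}e^{-2\bs\rho(1,z)}=\infty\quad\text{a.s.}
	\]
	In particular, $\hexp(\Lambda)\geq 2$.
\end{theorem}

We prepare three lemmas for the proof. Throughout the section, $\Lambda$ is as in the theorem, $S$ is a finite symmetric generating set and $J:=\Lambda\times\{1,2,3\}$. The norms are $\ell^2$-norms, and $e_j$ denotes the standard basis vector with index $j$. For $u:\Lambda\to\mathbb R$, let
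\[
	\energy(u):=\sum_{x\in\Lambda}\sum_{s\in S}(u(x)-u(xs))^2.
\]
Since $\Lambda$ is non-amenable, there exists $\kappa<\infty$ such that
\begin{equation}
	\label{eq:gap}
	\|u\|^2\leq\kappa\,\energy(u),\quad\forall u\in\ell^2(\Lambda).
\end{equation}
The assumption $\beta_1^{(2)}(\Lambda)=0$ means that whenever $\energy(u)<\infty$, there are finitely supported functions $u_k$ with $\energy(u-u_k)\to0$. By~\eqref{eq:gap}, the sequence $u_k$ converges in $\ell^2(\Lambda)$. Hence,
\begin{equation}
	\label{eq:dirichlet}
	\energy(u)<\infty\quad\Longrightarrow\quad u\text{ is the sum of a constant and an element of }\ell^2(\Lambda).
\end{equation}
We will also need the following instance of the MTP~\eqref{eq:MTP}: If $\bs f_x(j)$ is an equivariant function of $x\in\Lambda$ and $j\in J$, then
\begin{equation}
	\label{eq:MTP2}
	\expect{\|\bs f_1\|^2}=\sum_{i=1}^3\expect{\sum_{x\in\Lambda}\bs f_x(1,i)^2}.
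\end{equation}

\subsection{Equivariant Subspaces}

The first lemma says that a sparse family of vectors spans a small subspace. It is a standard property of the von Neumann dimension (see~\cite{Ga02}).

\begin{lemma}[Sparse Spans]
	\label{lem:span}
	Let $\bs v_a\in\ell^2(J)$, for $a\in\Lambda\times S$, be an equivariant family of vectors, and let $\bs R$ be the orthogonal projection onto their closed span. Then,
	\[
		\sum_{i=1}^3\expect{\|\bs Re_{(1,i)}\|^2}\leq\sum_{s\in S}\myprob{\bs v_{(1,s)}\neq0}.
	\]
\end{lemma}

\begin{proof}
	By normalizing the vectors, we may assume $\|\bs v_a\|\leq1$. First, assume that there is a finite set $\Delta\subseteq\Lambda$ such that every $\bs v_{(x,s)}$ is supported on $x\Delta\times\{1,2,3\}$. Then, $\bs Te_a:=\bs v_a$ defines a bounded operator from $\ell^2(\Lambda\times S)$ to $\ell^2(J)$. Let $\bs V$ be the partial isometry in its polar decomposition. It is the strong limit of $\bs T(\epsilon+\bs T^*\bs T)^{-1/2}$ as $\epsilon\to0$, and so, its matrix is equivariant. One has $\bs V\bs V^*=\bs R$, and $\bs Ve_a=0$ whenever $\bs v_a=0$. Send the mass $\langle\bs Ve_a,e_j\rangle^2$ from $a$ to $j$. The outgoing mass from $a$ is at most $1_{\{\bs v_a\neq0\}}$ and the incoming mass to $j$ is $\|\bs V^*e_j\|^2=\|\bs Re_j\|^2$. So, the claim follows from~\eqref{eq:MTP}.

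	In the general case, choose finite sets $\Delta_k\uparrow\Lambda$, restrict every $\bs v_{(x,s)}$ to $x\Delta_k\times\{1,2,3\}$, and let $\bs R_k$ be the projection onto the closed span of the restricted vectors. Then, $\bs R_k\bs v_a\to\bs v_a$ for each $a$, and hence, $\bs R_kw\to w$ for every $w$ in the range of $\bs R$. Therefore,
	\[
		\|\bs Re_j\|^2=\lim_k\langle\bs R_ke_j,\bs Re_j\rangle\leq\|\bs Re_j\|\liminf_k\|\bs R_ke_j\|.
	\]
	The claim is now implied by the first case and Fatou's lemma.
\end{proof}

\subsection{Random Cocycles}

\begin{definition}
	A \defstyle{random cocycle} is an equivariant family of vectors $\bs b(x,y)\in\ell^2(J)$, for $x,y\in\Lambda$, such that $\bs b(x,z)=\bs b(x,y)+\bs b(y,z)$ for all $x,y,z$.
\end{definition}

The next lemma is the point where the lack of integrability is handled. For results of this kind in the language of operator algebras, see~\cite{PeTh11} and~\cite{BHI18}.

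\begin{lemma}[Random Cocycles Are Bounded]
	\label{lem:cocycle}
	For every random cocycle $\bs b$, there exists an equivariant function $\bs N:\Lambda\to[0,\infty)$ such that almost surely,
	\[
		\|\bs b(x,y)\|\leq\bs N(x)+\bs N(y),\quad\forall x,y\in\Lambda.
	\]
\end{lemma}

\begin{proof}
	\textbf{Truncation.} For $t\in\mathbb N$, let $\bs Q_t$ be the projection onto the orthogonal complement of
	\[
		\{\bs b(x,xs):x\in\Lambda,\ s\in S,\ \|\bs b(x,xs)\|>t\}.
	\]
	These projections are increasing in $t$. By Lemma~\ref{lem:span},
	\[
		\expect{\|e_j-\bs Q_te_j\|^2}\leq\sum_{s\in S}\myprob{\|\bs b(1,s)\|>t}\to0,\quad\forall j\in J.
	\]
	So, almost surely, $\bs Q_t$ converges strongly to the identity. Let $\bs b^t:=\bs Q_t\bs b$. This is a random cocycle and $\|\bs b^t(x,xs)\|\leq t$ for all $x\in\Lambda$ and $s\in S$.

	\textbf{Primitives.} For $j\in J$, let $\bs u_j(x):=\bs b^t(x,1)(j)$. By~\eqref{eq:MTP2},
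	\[
		\sum_{i=1}^3\expect{\energy(\bs u_{(1,i)})}=\sum_{s\in S}\expect{\|\bs b^t(1,s)\|^2}\leq|S|t^2.
	\]
	By equivariance, it follows that almost surely, $\energy(\bs u_j)<\infty$ for all $j$. By~\eqref{eq:dirichlet}, the limit
	\[
		\bs f^t_x(j):=\lim_{y\to\infty}\bs b^t(x,y)(j)=\bs u_j(x)-\lim_{y\to\infty}\bs u_j(y)
	\]
	exists and belongs to $\ell^2(\Lambda)$ as a function of $x$. The first expression shows that $\bs f^t$ is equivariant. Also, \eqref{eq:MTP2} and~\eqref{eq:gap} give $\expect{\|\bs f^t_1\|^2}\leq\kappa|S|t^2$. Hence, $\bs f^t_x\in\ell^2(J)$ a.s. and
	\begin{equation}
		\label{eq:primitive}
		\bs f^t_x-\bs f^t_y=\bs Q_t\bs b(x,y).
	\end{equation}

	\textbf{Monotonicity.} Let $t<t'$ and $\bs g_x:=\bs Q_t\bs f^{t'}_x-\bs f^t_x$. By~\eqref{eq:primitive} and $\bs Q_t\bs Q_{t'}=\bs Q_t$, the vector $\bs g_x$ does not depend on $x$. Since $\expect{\|\bs g_1\|^2}<\infty$ and $\Lambda$ is infinite, \eqref{eq:MTP2} forces $\bs g=0$. Thus, $\|\bs f^t_x\|$ is nondecreasing in $t$. Let $\bs N(x)\in[0,\infty]$ be its limit. By letting $t\to\infty$ in~\eqref{eq:primitive}, one obtains $\|\bs b(x,y)\|\leq\bs N(x)+\bs N(y)$.

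	\textbf{Finiteness.} By~\eqref{eq:primitive}, $\|\bs f^t_x-\bs f^t_y\|\leq\|\bs b(x,y)\|$ for all $t$. So, the event $U:=\{\bs N(x)=\infty\}$ does not depend on $x$, and hence, is invariant. Let $\bs\varphi^t_x:=1_U\bs f^t_x/\|\bs f^t_x\|$, with the convention $0/0:=0$. This is equivariant and has norm at most one. By~\eqref{eq:MTP2}, the function $x\mapsto\bs\varphi^t_x(1,i)$ is in $\ell^2(\Lambda)$ a.s. Applying~\eqref{eq:gap} to it and using~\eqref{eq:MTP2} on both sides, we get
	\[
		\expect{\|\bs\varphi^t_1\|^2}\leq\kappa\sum_{s\in S}\expect{\|\bs\varphi^t_1-\bs\varphi^t_s\|^2}.
	\]
	As $t\to\infty$, the left hand side tends to $\myprob{U}$. On $U$ and for large $t$, one has $\|\bs\varphi^t_1-\bs\varphi^t_s\|\leq2\|\bs b(1,s)\|/\|\bs f^t_1\|$, which tends to zero. So, the right hand side tends to zero by bounded convergence. Therefore, $\myprob{U}=0$ and the lemma is proved.
\end{proof}

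\subsection{Dense Subforests}

Fix $a_1,a_2,a_3\in\Lambda$ that generate a free subgroup of rank three. Let $F$ be the graph on $\Lambda$ that has one edge $\{z,za_i\}$ for each $(z,i)\in J$. We identify $J$ with the set of edges of $F$. Every component of $F$ is a $6$-regular tree. The following is a special case of the pruning argument of~\cite{BLS99}; see also~\cite{Ha97}.

\begin{lemma}[Exponential Growth]
	\label{lem:forest}
	Let $\bs F_0$ be an equivariant random subgraph of $F$ that contains each edge with probability more than $2/3$. Then, with positive probability, for every $k\geq1$ there are at least $2^k$ vertices at graph-distance $k$ from $1$ in $\bs F_0$.
\end{lemma}

\begin{proof}
	Obtain $\bs F_{l+1}$ from $\bs F_l$ by deleting every edge that has an endpoint of degree at most $2$ in $\bs F_l$. Let $\bs F_\infty:=\bigcap_l\bs F_l$. Whenever an edge is deleted in step $l$, each of its endpoints that has degree at most $2$ in $\bs F_l$ sends unit mass to the other endpoint. A vertex is isolated after it sends mass. So, the outgoing mass of every vertex is at most $2$, and by~\eqref{eq:MTP}, the expected incoming mass is also at most $2$. Every deleted edge carries mass in some direction. Hence, the expected number of deleted edges at $1$ is at most $4$.

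	Since the expected degree of $1$ in $\bs F_0$ is more than $4$, the vertex $1$ is not isolated in $\bs F_\infty$ with positive probability. The degree of each vertex is eventually constant in $l$, and so, every non-isolated vertex of $\bs F_\infty$ has degree at least $3$. Since $F$ has no cycles, the claim follows.
\end{proof}

\subsection{Proof of the Lower Bound}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
	Let $\bs Z(x):=\sum_ze^{-2\bs\rho(x,z)}$ and assume that $\bs Z(1)<\infty$ with positive probability. This event is invariant. By conditioning on it, we may assume that $\bs Z(x)<\infty$ for all $x$ a.s.

	Choose $L$ such that $\myprob{\bs\rho(1,a_i)\leq L}>5/6$ for $i=1,2,3$. Call an edge $(z,i)$ \textit{short} if $\bs\rho(z,za_i)\leq L$. For $x\in\Lambda$, define a function $\bs w_x$ on $J$ by
	\[
		\bs w_x(z,i):=\big(\bs\rho(x,za_i)-\bs\rho(x,z)\big)1_{\{(z,i)\text{ is short}\}},
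	\]
	and let $\bs b(x,y):=\bs w_x-\bs w_y$. Lemma~\ref{lem:fourpoint} implies
	\[
		\|\bs b(x,y)\|^2\leq12\,e^{2\bs\rho(x,y)+2L}\bs Z(x)<\infty.
	\]
	So, $\bs b$ is a random cocycle. Let $\bs N$ be given by Lemma~\ref{lem:cocycle}, and choose $C$ such that $\myprob{\bs N(1)>C}<1/12$. Let $\bs F_0$ consist of the short edges both of whose endpoints satisfy $\bs N\leq C$. Each edge of $F$ belongs to $\bs F_0$ with probability more than $5/6-2/12=2/3$.

	Assume $y$ is joined to $1$ by a simple path in $\bs F_0$ with $k\geq1$ edges. Add the values of $\bs w_x$ on these edges, with signs according to the direction in which they are traversed from $1$ to $y$. The sum telescopes to $\bs\rho(x,y)-\bs\rho(x,1)$. This is equal to $\bs\rho(1,y)$ for $x=1$ and to $-\bs\rho(1,y)$ for $x=y$. Therefore, $2\bs\rho(1,y)$ is a signed sum of $k$ distinct coordinates of $\bs b(1,y)$. By the Cauchy--Schwarz inequality,
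	\[
		2\bs\rho(1,y)\leq\sqrt k\,\|\bs b(1,y)\|\leq\sqrt k\,\big(\bs N(1)+\bs N(y)\big)\leq2C\sqrt k.
	\]
	Now, Lemma~\ref{lem:forest} shows that with positive probability, $\bs Z(1)\geq2^ke^{-2C\sqrt k}$ for all $k$. This contradicts $\bs Z(1)<\infty$ and the theorem is proved.
\end{proof}

\section{Restriction to a Random Plane}
\label{sec:plane}

The bound of Theorem~\ref{thm:two} does not grow with the dimension. In this section, we amplify it by restricting the pseudo-metric to the plane $P$ defined in Subsection~\ref{subsec:notation}. We assume $n\geq3$ throughout the section. In particular, $h\geq2$.

\subsection{The View from a Typical Point of a Plane}

\begin{lemma}[Slicing Formula]
	\label{lem:slicing}
	For every $G$-equivariant random function $\bs g\geq0$ on $\XX\times\XX$,
	\[
		\expect{\int_P\bs g(o,y)\,d\vol_P(y)}=\expect{\int_{\XX}\bs g(o,y)\frac{4\pi\sinh^2d(o,y)}{A(d(o,y))}\,d\vol(y)}.
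	\]
\end{lemma}

\begin{proof}
	Since the stabilizer of $o$ is transitive on spheres, $\expect{\bs g(o,y)}=\psi(d(o,y))$ for some function $\psi$. In polar coordinates, both sides are equal to $\int_0^\infty\psi(r)\,4\pi\sinh^2r\,dr$.
\end{proof}

\begin{remark}
	This formula has the following meaning in the Palm theory of~\cite{Kh23}. Consider an independent Poisson process of planes $gP$ with a $G$-invariant intensity measure, and let $\Phi$ be the sum of their volume measures. Then, $\Phi$ is an equivariant random measure on $[\XX,o,\vol]$, which is singular unless $\XX=P$. Under its Palm distribution, the root lies on one additional plane, whose direction is uniform and is independent of $\bs g$. So, the left hand side is the expected mass that a typical point of $\Phi$ sends along its own plane. This interpretation is not needed in the proofs.
\end{remark}

The weight in Lemma~\ref{lem:slicing} decays like $e^{(2-h)r}$. The next proposition trades this decay for a smaller exponent. Hyperbolicity of $\bs\rho$ is not used in it.

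\begin{proposition}[Planes Are Thin]
	\label{prop:thin}
	Let $0<s<h$ and let $\bs\rho$ be an equivariant random pseudo-metric on $\XX$ that satisfies~\eqref{eq:integral}. Then,
	\[
		\int_Pe^{-2\bs\rho(o,y)}d\vol_P(y)<\infty\quad\text{a.s.}
	\]
\end{proposition}

\begin{proof}
	Let $t:=h/s>1$ and $\theta:=t\max\{s-2,0\}$. One has $\theta\leq h-2$. Indeed, this is clear if $s\leq2$, and otherwise, $\theta=h-2t$. By considering the cases $\bs\rho(o,y)\geq t\,d(o,y)$ and $\bs\rho(o,y)<t\,d(o,y)$ separately, one obtains
	\begin{equation}
		\label{eq:split}
		e^{-2\bs\rho(o,y)}\leq e^{-2t\,d(o,y)}+e^{-s\bs\rho(o,y)}e^{\theta\,d(o,y)}.
	\end{equation}
	The first term is integrable on $P$ since $t>1$. For the second term, let $\bs I(x):=\int_{\XX}e^{-s\bs\rho(x,y)}d\vol(y)$, fix $M<\infty$, and define the equivariant function
	\[
		\bs g(x,y):=1_{\{\bs I(x)\leq M\}}1_{\{d(x,y)\geq1\}}\,e^{-s\bs\rho(x,y)}e^{\theta\,d(x,y)}.
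	\]
	Since $\theta\leq h-2$, the function $4\pi e^{\theta r}\sinh^2r/A(r)$ is bounded on $[1,\infty)$ by some constant $c'$. So, Lemma~\ref{lem:slicing} gives
	\[
		\expect{\int_P\bs g(o,y)\,d\vol_P(y)}\leq c'\,\expect{1_{\{\bs I(o)\leq M\}}\bs I(o)}\leq c'M.
	\]
	Also, the second term in~\eqref{eq:split} is bounded on the unit ball. Hence, it is integrable on $P$ almost surely on the event $\bs I(o)\leq M$. By letting $M\to\infty$, the claim is proved.
\end{proof}

\subsection{Proof of the Main Theorem}
\label{subsec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
	The inequality $\hexp(\Gamma)\leq h$ is shown in Example~\ref{ex:action}. Assume that $\hexp(\Gamma)<s<h$. By Selberg's lemma, $\Gamma$ has a torsion-free subgroup of finite index that is contained in $G$. By Lemma~\ref{lem:monotone}, we may replace $\Gamma$ by this subgroup. Then, Lemma~\ref{lem:extension} and Proposition~\ref{prop:thin} provide an equivariant random strongly hyperbolic pseudo-metric $\bs\rho$ on $\XX$ such that $e^{-2\bs\rho(o,\cdot)}$ is integrable on $P$ a.s.

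	Let $\Lambda\subseteq H$ be the fundamental group of a closed orientable hyperbolic $3$-manifold. It is finitely generated and contains a non-abelian free subgroup. Also, $\beta_1^{(2)}(\Lambda)=0$ by~\cite{Do79}. If $D$ is a Borel fundamental domain for the action of $\Lambda$ on $P$, then
	\[
		\int_D\sum_{z\in\Lambda}e^{-2\bs\rho(o,zy)}d\vol_P(y)<\infty\quad\text{a.s.}
	\]
	By Fubini's theorem, there is a deterministic point $y\in D$ for which the inner sum is finite a.s. By the triangle inequality, $\sum_ze^{-2\bs\rho(y,zy)}<\infty$ a.s. as well. Since $\Lambda\subseteq G$, the function $(z,z')\mapsto\bs\rho(zy,z'y)$ is an equivariant random strongly hyperbolic pseudo-metric on $\Lambda$. This contradicts Theorem~\ref{thm:two}.
\end{proof}

\section{Some Applications of the Main Theorem}
\label{sec:applications}

\subsection{Real and Complex Hyperbolic Lattices}

We start with the general inequality. It extends the lower bounds of~\cite{Bo96} and~\cite{Sh00} from actions to arbitrary couplings, when the dimension is at least three.

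\begin{corollary}[Entropy Inequality]
	\label{cor:entropy}
	Let $\Gamma$ be a lattice of $\XX$, where $n\geq3$. Assume $\Gamma$ measure embeds in a countable group $\Gamma'$ that acts by isometries on a CAT($-1$) space $Z$. Then, $\delta(\Gamma',Z)\geq h(\XX)$.
\end{corollary}

\begin{proof}
	By Theorem~\ref{thm:main}, Lemma~\ref{lem:monotone} and Example~\ref{ex:action} respectively, one has $h(\XX)=\hexp(\Gamma)\leq\hexp(\Gamma')\leq\delta(\Gamma',Z)$.
\end{proof}

\begin{theorem}[Real Hyperbolic Lattices]
	\label{thm:real}
	Let $n,m\geq2$ and let $\Gamma$ and $\Gamma'$ be lattices in $\SO(n,1)$ and $\SO(m,1)$ respectively. Then, $\Gamma$ measure embeds in $\Gamma'$ if and only if $n\leq m$. Also, $\Gamma$ and $\Gamma'$ are measure equivalent if and only if $n=m$.
\end{theorem}

\begin{proof}
	If $n\leq m$, then $\Gamma$ is a discrete subgroup of $\SO(m,1)$, and so, it measure embeds in $\Gamma'$. If $n=m$, this coupling is a measure equivalence. Conversely, assume $\Gamma$ measure embeds in $\Gamma'$. If $n=2$, then $n\leq m$ trivially. If $n\geq3$, then Corollary~\ref{cor:entropy} gives $n-1\leq m-1$. Finally, a measure equivalence is a measure embedding in both directions.
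\end{proof}

\begin{theorem}[Complex Versus Real]
	\label{thm:complex}
	If $n\geq3$, then no lattice in $\SU(n,1)$ is measure equivalent to a lattice in $\SO(m,1)$ for any $m\geq2$.
\end{theorem}

\begin{proof}
	Assume two such lattices are ME. The $n$-th $L^2$-Betti number of the first one is nonzero~\cite{Bo85}. By Gaboriau's proportionality theorem~\cite{Ga02}, the same holds for the second one, and hence, $m=2n$. On the other hand, Corollary~\ref{cor:entropy} gives $2n\leq m-1$. This is a contradiction.
\end{proof}

\begin{remark}
	Orbit equivalent free probability measure preserving actions give rise to a measure equivalence (see~\cite{Fu11}). So, lattices in $\SO(n,1)$ and $\SO(m,1)$ have no such actions if $n\neq m$. In addition, for a free ergodic probability measure preserving action of such a lattice $\Gamma$ on $\Omega$, Popa and Vaes~\cite{PoVa14} proved that $L^\infty(\Omega)$ is the only Cartan subalgebra of $L^\infty(\Omega)\rtimes\Gamma$ up to unitary conjugacy. Hence, this factor determines the orbit equivalence relation, and by Theorem~\ref{thm:real}, it determines $n$.
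\end{remark}

\subsection{Lattices in Simple Lie Groups}

\begin{corollary}
	\label{cor:simple}
	Let $G_1$ and $G_2$ be connected non-compact simple Lie groups with trivial center, and assume a lattice in $G_1$ is measure equivalent to a lattice in $G_2$. Then, either $G_1$ and $G_2$ are isomorphic, or one of them is locally isomorphic to $\SO(4,1)$ and the other one to $\SU(2,1)$.
\end{corollary}

\begin{proof}
	If one of the groups has real rank at least two, then they are isomorphic by~\cite{Zi80,Fu99}. So, assume both have rank one. The Cowling--Haagerup constant of a lattice is $1$ in the real and complex cases, $2n-1$ for $\Sp(n,1)$ with $n\geq2$, and $21$ in the octonionic case~\cite{CoHa89}. It is an ME invariant (see~\cite{CoZi89} and~\cite{Fu11}). Also, by~\cite{Bo85} and~\cite{Ga02}, the real dimensions of the two symmetric spaces are either equal or both odd. In particular, $\Sp(11,1)$ is distinguished from the octonionic group, since the dimensions are $44$ and $16$.

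	Thus, if $G_1$ and $G_2$ are not isomorphic, they fall in case~(i) or case~(ii) of Subsection~\ref{intro:literature}. The former is excluded by Theorem~\ref{thm:real}. In the latter, Theorem~\ref{thm:complex} leaves only $n=2$.
\end{proof}

The proof of Theorem~\ref{thm:main} does not apply to the complex hyperbolic plane, because this space contains no totally geodesic copy of $\mathbb H^3_{\mathbb R}$. For its lattices, Theorem~\ref{thm:two} and Example~\ref{ex:action} give only $2\leq\hexp\leq4$. This leads to the following question.

\begin{problem}
	\label{prob:SU21}
	Is the hyperbolic exponent of the lattices in $\SU(2,1)$ equal to $4$?
\end{problem}

Since the lattices in $\SO(4,1)$ have exponent $3$, any lower bound larger than $3$ would remove the exception in Corollary~\ref{cor:simple}.

\end{document}
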